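# Ground state energy of two-dimensional dilute Fermi gases to second order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the ground state energy density of a dilute Fermi gas in two dimensions to second order in the inverse logarithm of the density. This proves the planar counterpart of the Huang–Yang formula, for which only an upper bound was available. The result holds in the thermodynamic limit, for any number of spin states and any polarization, and it covers repulsive radial interactions including hard discs.

## 1 Introduction

In 1957, Huang and Yang [HY] predicted the energy of a dilute three-dimensional Fermi gas to second order in the scattering length. The first-order term was proved in [LSS] and rederived by Bogoliubov-type methods in [FGHP]. The second-order term was established in [GHNS1, GHNS2]; see also [CWZ].

In two dimensions the small parameter is an inverse logarithm. Consider two equally populated spin states with total density $\rho$, Fermi momentum $k_F$ and scattering length $a$. The work of Bloom [Blo] and of Engelbrecht, Randeria and Zhang [ERZ] predicts the energy density

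$$
e=\pi\rho^2\Big(1+\frac1L+\frac{3-4\ln2}{4L^2}+o(L^{-2})\Big),\qquad L=\ln\frac{2e^{-\gamma_E}}{k_Fa},\tag{1}
$$

where $\gamma_E$ is Euler's constant. The terms $1+1/L$ were proved by Lieb, Seiringer and Solovej [LSS]. Hainzl, Saxler and Seiringer [HSS] recently obtained an upper bound that includes the term of order $L^{-2}$. To our knowledge, the matching lower bound has remained open. For the two-dimensional Fermi gas in the mean-field regime see [CL], and for the dilute two-dimensional Bose gas see [FGJMO].

In this paper we prove (1) and its extension to arbitrary spin populations. The method comes from Reichmann's work on the dynamics of two-dimensional focusing Bose gases [Rei], from which we take two ideas:

- In the plane, a short-range interaction is bounded by the kinetic energy times the *logarithm* of its inverse range [Rei, Lemma 8].
- The pair creation term can be traded for a commutator with the generator, after dividing its kernel by the shifted free energy [Rei, proof of Lemma 5(ii)].

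We prove a fermionic version of the first bound, valid also at the Fermi surface, in which the Pauli principle removes the need to truncate the particle number. The commutator in the second idea is a time derivative in [Rei]. Here it has zero expectation in a ground state, and this identifies the second-order energy from both sides at once.

### 1.1 Setting

We consider fermions with $q\ge2$ spin states and $N_\sigma$ particles of spin $\sigma$. The Hamiltonian

$$
H=\sum_{j=1}^N-\Delta_j+\sum_{1\le i<j\le N}V(x_i-x_j),\qquad N=\sum_\sigma N_\sigma,\tag{2}
$$

is defined as a quadratic form on $\bigotimes_\sigma\bigwedge^{N_\sigma}L^2([0,\ell]^2)$ with Dirichlet boundary conditions.

**Assumption 1.** The function $V\colon\mathbb R^2\to[0,\infty]$ is measurable, radial, not zero almost everywhere, and vanishes for $|x|>R_0$.

Let $e=e(\rho_1,\dots,\rho_q)$ be the limit of $\ell^{-2}\inf\operatorname{spec}H$ as $\ell\to\infty$ with $N_\sigma/\ell^2\to\rho_\sigma>0$. At low density this limit exists and does not depend on the sequence [Rue, Rob]. Since $V\ge0$, it is nondecreasing in each $\rho_\sigma$.

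The scattering length $a\in(0,R_0]$ is defined, for any $b>R_0$, by

$$
\min\Big\{\int_{|x|\le b}\big(2|\nabla f|^2+Vf^2\big):f=1\text{ on }|x|=b\Big\}=\frac{4\pi}{\ln(b/a)}.\tag{3}
$$

The minimizer is radial and nondecreasing, satisfies $0\le f\le1$, and equals $\ln(|x|/a)/\ln(b/a)$ for $R_0\le|x|\le b$. For bounded $V$ it solves $2\Delta f=Vf$. See [LSSY, Appendix C]. By weak compactness and Fatou's lemma in (3), the scattering length of $\min(V,n)$ increases to $a$ as $n\to\infty$.

### 1.2 Notation

Constants $C$, and those implicit in $O(\cdot)$, depend only on $q$ unless stated otherwise. We write $M=\ln L$, $\langle X\rangle_\xi=\langle\xi,X\xi\rangle$ and $\hat\omega(p)=\int e^{-ip\cdot x}\omega(dx)$.

The Bessel function $J_0$ satisfies $|J_0(t)|\le Ct^{-1/2}$ and

$$
\int_s^\infty J_0(t)^j\,\frac{dt}{t}=\ln\frac{2e^{-\gamma_E}}{s}+O(s^2),\qquad j=1,2.\tag{4}
$$

The case $j=1$ is classical. The case $j=2$ follows from it, because $J_0(t)^2$ is the average of $J_0(t|u-v|)$ over $u,v$ on the unit circle, and $\ln|u-v|$ has average zero.

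## 2 Main results and proof strategy

### 2.1 Main results

Set $k_\sigma=\sqrt{4\pi\rho_\sigma}$ and $k_F=\max_\sigma k_\sigma$. Let $L$ be as in (1), and put $g=4\pi/L$. For $\sigma\ne\tau$ define

$$
S_{\sigma\tau}(k)=\frac1{(2\pi)^4}\int_{|p|\le k_\sigma<|p+k|}\int_{|p'|\le k_\tau<|p'-k|}\frac{dp'\,dp}{|p+k|^2+|p'-k|^2-|p|^2-|p'|^2},\tag{5}
$$

$$
G_{\sigma\tau}=\frac1{(2\pi)^2}\int_{\mathbb R^2}\Big(S_{\sigma\tau}(k)-\frac{\rho_\sigma\rho_\tau}{2|k|^2}\mathbb 1(|k|>k_F)\Big)dk.\tag{6}
$$

The proof of Lemma 6 shows that (6) converges absolutely. The predicted energy density is

$$
e_*=2\pi\sum_\sigma\rho_\sigma^2+\sum_{\sigma<\tau}\big(g\rho_\sigma\rho_\tau-g^2G_{\sigma\tau}\big).\tag{7}
$$

**Theorem 1 (Second-order energy).** *Let $V$ satisfy Assumption 1. There is a constant $C$, depending only on $q$, such that if $L\ge C$ and $k_FR_0\le L^{-10}$, then*

$$
|e-e_*|\le Ck_F^4\,L^{-5/2}(\ln L)^2.\tag{8}
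$$

**Remarks.**

1. For fixed $V$, both hypotheses hold at all sufficiently small densities. The bound is uniform in $V$ and in the polarization.
2. The main new statement is the lower bound on $e$. For two spin states, an upper bound at this order is due to [HSS]. We give an independent proof of the upper bound, so that both bounds carry the same explicit coefficient.
3. We do not expect the error in (8) to be optimal. The next term is predicted to be of order $L^{-3}$ [BBFM].

**Corollary 2 (Decaying potentials and the unpolarized gas).** *Let $V\ge0$ be radial and not zero almost everywhere. Suppose that $V(x)\le C_V|x|^{-2-\delta}$ for large $|x|$, with $\delta>0$. Let $a_R$ be the scattering length of $V\mathbb 1(|x|\le R)$. Then $a=\lim_{R\to\infty}a_R$ is finite, and (8) holds for all sufficiently small $k_F$. If $\rho_\sigma=\rho/q$ for all $\sigma$, then*

$$
e=\frac{2\pi\rho^2}{q}\Big(1+\frac{q-1}{L}+\frac{(q-1)(3-4\ln2)}{4L^2}+O\big(L^{-5/2}(\ln L)^2\big)\Big).\tag{9}
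$$

For $q=2$ this is (1).

### 2.2 Roadmap of the proof

We compare $H$ with a Hamiltonian $\mathbb H$ whose coupling constant is of order $1/L$ and whose momenta are cut off at a power $K$ of $L$. Because of the logarithmic bound in Section 3, the large cut-off costs only powers of $\ln L$. That bound also shows that, apart from Hartree terms, the only relevant part of the interaction is the one that creates or annihilates two particle-hole pairs.

In Section 4 we compute the energy of the resulting pair Hamiltonian from the commutator identity. The particle-hole formalism follows [FGHP], and the heat kernel representation of the energy denominator follows [GHNS1]. In Section 5 we deduce the energy of $\mathbb H$.

Section 6 relates $H$ to $\mathbb H$. For the lower bound we replace the potential by a soft one, using only the kinetic energy of large momenta. This idea goes back to [Dys, LSS], but our version must be exact to second order. We obtain it by completing squares and bounding an odd operator by its anticommutator, as in [CHN, GHNS2]. For the upper bound we multiply a correlated state by a Jastrow factor in a small box, in the spirit of [LSS, FGJMO]. Section 7 completes the proofs.

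## 3 Excitations of the Fermi sea

By scaling we take $k_F=1$, and we assume that $L$ is large. Let $\Lambda$ be the torus of side $\ell$, with momenta $p\in\Lambda^*=(2\pi/\ell)\mathbb Z^2$. We use a cut-off $K$, Fermi radii $r_\sigma$ and an energy shift $\varepsilon$, subject to

$$
\ell\ge L^7,\qquad L\le K\le L^{10},\qquad k_\sigma\le r_\sigma\le k_\sigma+C_0L^{-5},\qquad\varepsilon=L^{-2}.\tag{10}
$$

The absolute constant $C_0$ is fixed in Section 7.

Let $\Omega$ be the Slater determinant that fills the discs $|p|\le r_\sigma$. Denote its particle numbers by $n_\sigma=\bar\rho_\sigma|\Lambda|$ and its kinetic energy by $E_0$. Counting lattice points gives

$$
\bar\rho_\sigma=\rho_\sigma+O(L^{-5}),\qquad E_0/|\Lambda|=2\pi\sum_\sigma\rho_\sigma^2+O(L^{-5}).
$$

Let $a_{p\sigma}$ be the fermionic annihilation operators, and set $a_{x\sigma}(m)=|\Lambda|^{-1/2}\sum_pm(p)e^{ip\cdot x}a_{p\sigma}$. For vectors $\xi_x$ depending on $x\in\Lambda$, write $\|\xi_x\|_\Lambda^2=\int_\Lambda\|\xi_x\|^2dx$. The anticommutation relations and Parseval's identity give

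$$
\|a_{x\sigma}(m)\|^2=\frac1{|\Lambda|}\sum_p|m(p)|^2,\qquad\|a_{x\sigma}(m)\xi\|_\Lambda^2=\sum_p|m(p)|^2\|a_{p\sigma}\xi\|^2.\tag{11}
$$

Let $\phi_{x\sigma}$, $\phi^<_{x\sigma}$ and $\phi^>_{x\sigma}$ correspond to the indicator functions of $|p|\le K$, $|p|\le2$ and $2<|p|\le K$, respectively. Thus $\|\phi_{x\sigma}\|\le CK$ and $\|\phi^<_{x\sigma}\|\le C$.

Until the end of Section 5 we work on the finite-dimensional Fock space $\mathcal F_K$ of the modes $|p|\le K$. Its number operators are $\mathcal M_\sigma=\sum_{|p|\le K}a^*_{p\sigma}a_{p\sigma}$.

Put $c_{p\sigma}=a_{p\sigma}$ for $|p|>r_\sigma$ and $c_{p\sigma}=a^*_{-p,\sigma}$ for $|p|\le r_\sigma$. These operators annihilate $\Omega$. Define

$$
e_\sigma(p)=\big||p|^2-r_\sigma^2\big|+\varepsilon,\qquad\mathbb K=\sum_{\sigma,\,|p|\le K}e_\sigma(p)c^*_{p\sigma}c_{p\sigma},\qquad\mathcal N=\sum_{\sigma,\,|p|\le K}c^*_{p\sigma}c_{p\sigma}.
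$$

In two dimensions the density of states is bounded:

$$
\#\{p\in\Lambda^*:e_\sigma(p)\le E\}\le CE|\Lambda|\qquad\text{for all }E>0.\tag{12}
$$

Indeed, the set is empty for $E<\varepsilon$. For $E\ge\varepsilon\ge1/\ell$ it lies in an annulus or disc of area at most $2\pi E$, whose $C/\ell$-neighborhood has area at most $CE$.

An *annihilation field* is a family

$$
\gamma_x=|\Lambda|^{-1/2}\sum_{|p|\le K}m(p)e^{ip\cdot x}c_{p\sigma},\qquad|m|\le1.
$$

This class is invariant under shifts of $x$. The analogue of (11) holds for it, so $\|\gamma_x\xi\|^2_\Lambda\le\langle\mathcal N\rangle_\xi$. We denote by $\alpha_{x\sigma}$ and $\beta_{x\sigma}$ the fields with $m=\mathbb 1(|p|>r_\sigma)$ and $m=\mathbb 1(|p|\le r_\sigma)$. Then $\phi_{x\sigma}=\alpha_{x\sigma}+\beta^*_{x\sigma}$ and $\|\beta_{x\sigma}\|\le C$.

The next lemma is our substitute for [Rei, Lemma 8].

**Lemma 3 (Logarithmic bound).** *Let $\xi\in\mathcal F_K$ be normalized. For all annihilation fields $\gamma,\gamma'$, all $z$, and all spins $\sigma,\tau$,*

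$$
\|\gamma_x\gamma'_x\xi\|_\Lambda^2\le CM\langle\mathbb K\rangle_\xi,\tag{13}
$$

$$
\|(\phi_{x+z,\sigma}\phi_{x\tau}-\phi^<_{x+z,\sigma}\phi^<_{x\tau})\xi\|_\Lambda^2\le CM\langle\mathbb K\rangle_\xi,\tag{14}
$$

$$
\langle\mathcal N\rangle_\xi\le C|\Lambda|^{1/2}\langle\mathbb K\rangle_\xi^{1/2}.\tag{15}
$$

*Proof.* Let $\gamma^j$, $\gamma'^j$ and $\mathbb K^j$ be the parts of $\gamma$, $\gamma'$ and $\mathbb K$ with $2^j\le e_\sigma(p)<2^{j+1}$. By (10), at most $CM$ integers $j$ occur. Ordering the two factors by energy gives

$$
\gamma_x\gamma'_x=\sum_j\gamma_x^{\le j}\gamma_x'^j-\sum_j\gamma_x'^{<j}\gamma_x^j.
$$

By (11) and (12), $\|\gamma^{\le j}_x\|^2\le C2^j$ and $\|\gamma_x'^j\xi\|^2_\Lambda\le2^{-j}\langle\mathbb K^j\rangle_\xi$. The same bounds hold with $\gamma$ and $\gamma'$ exchanged. Hence

$$
\|\gamma_x\gamma_x'\xi\|_\Lambda\le C\sum_j\langle\mathbb K^j\rangle_\xi^{1/2},
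$$

and the Cauchy–Schwarz inequality gives (13).

For (14), write $\phi=\phi^<+\phi^>$. The field $\phi^>$ is an annihilation field, and $e_\sigma\ge1$ on its support. The term $\phi^>\phi^>$ is therefore covered by (13). The mixed terms are bounded using $\|\phi^<\|\le C$ and $\|\phi^>_{x\sigma}\xi\|^2_\Lambda\le\langle\mathbb K\rangle_\xi$.

Finally, (12) gives $\mathcal N\le\mathbb K/E+CE|\Lambda|$ for every $E>0$. Optimizing over $E$ yields (15). ∎

Let $\omega$ be a rotation-invariant probability measure supported in $|z|\le1/L$. We define the cut-off interaction

$$
W=\sum_{\sigma<\tau}\int\omega(dz)\int_\Lambda\phi^*_{x+z,\sigma}\phi_{x+z,\sigma}\phi^*_{x\tau}\phi_{x\tau}\,dx
$$

and its pair creation part

$$
Q^*=\sum_{\sigma<\tau}\int\omega(dz)\int_\Lambda\alpha^*_{x+z,\sigma}\beta^*_{x+z,\sigma}\alpha^*_{x\tau}\beta^*_{x\tau}\,dx.
$$

**Lemma 4.** *We have*

$$
W=|\Lambda|\sum_{\sigma<\tau}\bar\rho_\sigma\bar\rho_\tau+\sum_{\sigma\ne\tau}\bar\rho_\tau(\mathcal M_\sigma-n_\sigma)+Q+Q^*+\mathcal R,\tag{16}
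$$

*where, for normalized $\xi$,*

$$
|\langle Q\rangle_\xi|\le C\big(M|\Lambda|\langle\mathbb K\rangle_\xi\big)^{1/2},\qquad|\langle\mathcal R\rangle_\xi|\le CM\langle\mathbb K\rangle_\xi+CM^{1/2}|\Lambda|^{1/4}\langle\mathbb K\rangle_\xi^{3/4}.\tag{17}
$$

*Proof.* For each spin,

$$
\phi^*\phi=\bar\rho+\alpha^*\beta^*+\beta\alpha+\alpha^*\alpha-\beta^*\beta.
$$

Multiplying out gives (16). The remainder $\mathcal R$ consists of the quartic monomials that contain both creation and annihilation fields. Since $\sigma\ne\tau$, they can be put in normal order without producing contractions.

A monomial with two fields of each kind is bounded by $CM\langle\mathbb K\rangle_\xi$, by the Cauchy–Schwarz inequality and (13).

If a monomial has three fields of one kind, one of these three is a $\beta$ or $\beta^*$, which is bounded. The monomial is then bounded by $C(M\langle\mathbb K\rangle_\xi)^{1/2}\langle\mathcal N\rangle_\xi^{1/2}$, and we apply (15).

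In $Q$ we estimate both factors $\beta$ in norm and apply (13) to the two factors $\alpha$. ∎

## 4 The pair Hamiltonian

We now study $\mathbb P(s)=\mathbb K+s(Q+Q^*)$. This operator commutes with every $\mathcal M_\sigma$. It therefore preserves the subspace $\mathcal F_K^0$ on which $\mathcal M_\sigma=n_\sigma$ for all $\sigma$, and this subspace contains $\Omega$. Define

$$
I=\frac1{|\Lambda|^3}\sum_{\sigma<\tau}\ \sum_{\substack{|p|\le r_\sigma<|p+k|\le K\\|p'|\le r_\tau<|p'-k|\le K}}\frac{\hat\omega(k)^2}{e_\sigma(p)+e_\sigma(p+k)+e_\tau(p')+e_\tau(p'-k)}.\tag{18}
$$

**Lemma 5 (Energy of the pair Hamiltonian).** *Let $0\le s\le20/L$, and let $E(s)$ be the lowest eigenvalue of $\mathbb P(s)$ on $\mathcal F_K$ or on $\mathcal F_K^0$. In both cases,*

$$
\big|E(s)+s^2I|\Lambda|\big|\le CM^2L^{-3}|\Lambda|.
$$

*Every corresponding normalized eigenvector $\xi$ satisfies*

$$
\langle\mathbb K\rangle_\xi\le CML^{-2}|\Lambda|,\qquad\langle\mathcal N\rangle_\xi\le CM^{1/2}L^{-1}|\Lambda|.\tag{19}
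$$

*Proof.* Testing with $\Omega$ shows that $E(s)\le0$. By (17), this implies $\langle\mathbb K\rangle_\xi\le Cs(M|\Lambda|\langle\mathbb K\rangle_\xi)^{1/2}$. Together with (15), this proves (19).

**Step 1: The commutator identity.** For an annihilation field $\gamma$, let $\gamma^t$ be the field obtained by multiplying $m(p)$ by $e^{-te_\sigma(p)}$. Set

$$
T^*=\sum_{\sigma<\tau}\int_0^\infty dt\int\omega(dz)\int_\Lambda\alpha^{t*}_{y+z,\sigma}\beta^{t*}_{y+z,\sigma}\alpha^{t*}_{y\tau}\beta^{t*}_{y\tau}\,dy.
$$

The kernel of $T^*$ is that of $Q^*$ divided by the sum of the four energies. Hence $[\mathbb K,T^*]=Q^*$. Also $[Q^*,T^*]=0$. Since $\xi$ is an eigenvector of $\mathbb P(s)$,

$$
0=\langle[\mathbb P(s),T^*]\rangle_\xi=\langle Q^*\rangle_\xi+s\langle[Q,T^*]\rangle_\xi.\tag{20}
$$

**Step 2: Evaluation of $[Q,T^*]$.** By Wick's theorem, $[Q,T^*]$ is the sum of the normal-ordered terms of $QT^*$ with $j=1,2,3$ or $4$ contractions. A field contracts only with a field of the same spin and the same type, $\alpha$ or $\beta$. The terms with $j=4$ add up to $\langle\Omega,QT^*\Omega\rangle=I|\Lambda|$.

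Fix $t$ and the shifts $z$ in $Q$ and in $T^*$. A term with $j\le3$ has an expectation of the form

$$
\pm\iint h_1(x-y)\cdots h_j(x-y)\,\langle\Gamma_y^t\xi,\Gamma_x\xi\rangle\,dx\,dy.
$$

Here $\Gamma_x$ is the product of the $4-j$ uncontracted fields of $Q$, and $\Gamma^t_y$ is the corresponding product for $T$. The contractions are

$$
h_i(x)=\frac1{|\Lambda|}\sum_pm_i(p)e^{ip\cdot x},
$$

where $|m_i(p)|\le e^{-te_\sigma(p)}$ and $m_i$ has the support of the contracted field.

Convolution with $h_1\cdots h_j$ has norm at most $\|m_1\|_\infty\prod_{i\ge2}|\Lambda|^{-1}\sum_p|m_i(p)|$ on $L^2(\Lambda)$, for any ordering of the factors. The term is bounded by this number times $\|\Gamma_x^t\xi\|_\Lambda\|\Gamma_x\xi\|_\Lambda$. By (12) and $e_\sigma\ge\varepsilon$,

$$
\Theta(t):=\max_\sigma\frac1{|\Lambda|}\sum_{|p|\le K}e^{-te_\sigma(p)}\le C\min\big(K^2,t^{-1}e^{-\varepsilon t/2}\big),\qquad\int_0^\infty\Theta(t)\,dt\le CM.
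$$

- *Three contractions.* At least one is of type $\beta$. We do not put it first, so its factor is at most $C$. The term is bounded by $C\Theta(t)\langle\mathcal N\rangle_\xi$.
- *Two contractions.* By (13), the term is bounded by $C\Theta(t)M\langle\mathbb K\rangle_\xi$.
- *One contraction.* The convolution has norm at most $e^{-\varepsilon t}$. Both $\Gamma_x$ and $\Gamma^t_y$ contain a field of type $\beta$, and we have $\|\beta\|\le C$ and $\|\beta^t\|\le Ct^{-1/2}$. By (13), the term is bounded by $Ct^{-1/2}e^{-\varepsilon t}M\langle\mathbb K\rangle_\xi$.

We integrate over $t$ and the shifts, and use (19) and $\varepsilon^{-1/2}=L$. This gives

$$
\big|\langle[Q,T^*]\rangle_\xi-I|\Lambda|\big|\le CM\langle\mathcal N\rangle_\xi+C(M^2+ML)\langle\mathbb K\rangle_\xi\le CM^2L^{-1}|\Lambda|.\tag{21}
$$

**Step 3: Integration in the coupling constant.** The function $E$ is concave and Lipschitz, and $E(0)=0$. Wherever it is differentiable, $E'(s)=\langle Q+Q^*\rangle_\xi$. By (20) and (21),

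$$
E'(s)=-2sI|\Lambda|+O(M^2L^{-2}|\Lambda|).
$$

Integrating from $0$ to $s$ proves the lemma. ∎

## 5 The cut-off Hamiltonian

We first evaluate $I$. Regarding $\hat\omega$ as a function of $|k|$, put

$$
X=\int_1^K\hat\omega(t)^2\,\frac{dt}t\in[0,10M].
$$

**Lemma 6.** *We have $|G_{\sigma\tau}|\le C$ and*

$$
I=\sum_{\sigma<\tau}\Big(G_{\sigma\tau}+\frac{\rho_\sigma\rho_\tau}{4\pi}X\Big)+O(M/L).
$$

*Proof.* **Step 1: From the sum to an integral.** For $|p|,|p'|\le2$, the fraction in (18) is at most $C\varepsilon^{-1}(1+|k|^2)^{-1}$. Its gradient in $(p,p',k,r_\sigma,r_\tau)$ is at most $C\varepsilon^{-2}(1+|k|^2)^{-1}$.

Replacing the sum by an integral, and the radii $r_\sigma$ by $k_\sigma$, moves these variables by $O(L^{-5})$. Such a move affects the constraints only if one of $p,p+k,p',p'-k$ lies within $CL^{-5}$ of a bounding circle. For fixed $k$, this confines $(p,p')$ to a set of measure at most $CL^{-5}$. The total error is therefore at most $CL^{-5}\varepsilon^{-2}\ln K\le CM/L$.

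**Step 2: Removing $\varepsilon$.** The denominator is now $D+4\varepsilon$, where $D$ is the denominator in (5). If $D\le t$, then each of $p$, $p'$ and $p+k$ lies in an annulus of area at most $\pi t$. So the set $\{D\le t\}$ has measure at most $(\pi t)^3$. Moreover, $D\ge|k|^2$ for $|k|\ge10$.

Hence $\int D^{-2}\le C$, and dropping $4\varepsilon$ costs $O(\varepsilon)$. The same argument gives $\int_{|k|\le10}S_{\sigma\tau}\le C$.

**Step 3: Large momenta.** For $|k|\ge10$ the constraints on $p+k$ and $p'-k$ in (5) hold automatically, and $D=2|k|^2+2k\cdot(p-p')$. In the expansion of $1/D$, the term linear in $p-p'$ integrates to zero. Thus

$$
S_{\sigma\tau}(k)=\frac{\rho_\sigma\rho_\tau}{2|k|^2}+O(|k|^{-4}),
$$

so (6) converges absolutely and is bounded.

Replacing the conditions $|p+k|,|p'-k|\le K$ by $|k|\le K$ costs $O(1/K)$. We are left with $(2\pi)^{-2}\int_{|k|\le K}\hat\omega^2S_{\sigma\tau}$. Add and subtract the counterterm in (6). The counterterm contributes $\rho_\sigma\rho_\tau X/(4\pi)$. Since $|1-\hat\omega(k)^2|\le|k|^2/L^2$, the rest equals $G_{\sigma\tau}+O(ML^{-2})$. ∎

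Define the cut-off Hamiltonian on $\mathcal F_K$ by

$$
\mathbb H=\sum_{\sigma,\,|p|\le K}|p|^2a^*_{p\sigma}a_{p\sigma}+\lambda W.
$$

**Lemma 7 (Energy of the cut-off Hamiltonian).** *Suppose that*

$$
\frac{4\pi}\lambda+X=L+O(L^{-1/2}).\tag{22}
$$

*(i) On $\mathcal F_K$,*

$$
\mathbb H\ge\big(e_*-CM^2L^{-5/2}\big)|\Lambda|+L^{-1/2}\mathbb K-C\sum_\sigma|\mathcal M_\sigma-n_\sigma|.
$$

*(ii) There is a normalized $\Phi\in\mathcal F_K^0$ with*

$$
\langle\mathbb H\rangle_\Phi\le\big(e_*+CM^2L^{-5/2}\big)|\Lambda|,\qquad\langle\mathbb K\rangle_\Phi\le CML^{-2}|\Lambda|.
$$

*Proof.* The kinetic energy equals $E_0+\mathbb K-\varepsilon\mathcal N+\sum_\sigma r_\sigma^2(\mathcal M_\sigma-n_\sigma)$. Together with (16), this gives

$$
\mathbb H=E_0+\lambda|\Lambda|\sum_{\sigma<\tau}\bar\rho_\sigma\bar\rho_\tau+\sum_\sigma\mu_\sigma(\mathcal M_\sigma-n_\sigma)+\mathbb P(\lambda)+\lambda\mathcal R-\varepsilon\mathcal N,\tag{23}
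$$

with numbers $0\le\mu_\sigma\le C$.

By (22), $\lambda=g+g^2X/(4\pi)+O(L^{-5/2})$. When we insert Lemma 6, the terms containing $X$ cancel, and

$$
\frac{E_0}{|\Lambda|}+\lambda\sum_{\sigma<\tau}\bar\rho_\sigma\bar\rho_\tau-\lambda^2I=e_*+O(L^{-5/2}).\tag{24}
$$

Put $\eta=L^{-1/2}$. From (15), (17) and Young's inequality,

$$
\pm(\lambda\mathcal R-\varepsilon\mathcal N)\le\eta\mathbb K+C\big(\lambda^4M^2\eta^{-3}+\varepsilon^2\eta^{-1}\big)|\Lambda|\le\eta\mathbb K+CM^2L^{-5/2}|\Lambda|.\tag{25}
$$

Lemma 5 and the bound $I\le CM$ give

$$
\mathbb P(\lambda)-2\eta\mathbb K=(1-2\eta)\,\mathbb P\Big(\frac\lambda{1-2\eta}\Big)\ge-\big(\lambda^2I+CML^{-5/2}\big)|\Lambda|.
$$

With (23)–(25), this proves (i).

For (ii), let $\Phi$ be a ground state of $\mathbb P(\lambda)$ on $\mathcal F_K^0$. The claim follows from Lemma 5 and (23)–(25). ∎

## 6 From the full to the cut-off Hamiltonian

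Let $H_\Lambda$ be the operator (2) on the torus, with $V$ periodized and with $n_\sigma$ particles of spin $\sigma$.

The full Fock space is the tensor product of $\mathcal F_K$ and the Fock space of the modes $|p|>K$. Inequalities between even operators on $\mathcal F_K$ therefore remain valid on it. We denote by $\mathcal N_>$ the number of particles with $|p|>K$, and we write $a_{x\sigma}=a_{x\sigma}(1)$.

**Lemma 8 (Lower comparison).** *Let $V$ be bounded, with $R_0\le L^{-3}$. Take*

$$
K=L,\qquad r_\sigma=k_\sigma,\qquad\omega=\delta_0,\qquad\lambda=\frac{4\pi}{L-\ln K}.
$$

*If $\ell$ is large enough, depending on $V$ and $L$, then every normalized $\psi$ in the form domain of $H_\Lambda$ satisfies*

$$
\langle H_\Lambda\rangle_\psi\ge\langle\mathbb H\rangle_\psi-CML^{-1}\langle\mathbb K\rangle_\psi+\tfrac12K^{3/2}\langle\mathcal N_>\rangle_\psi-CL^{-5/2}|\Lambda|.
$$

*Proof.* Let $f_0\ge0$ solve $2\Delta f_0=Vf_0$, normalized by $f_0=(4\pi)^{-1}\ln(|x|/a)$ for $|x|\ge R_0$. Then $\nu=Vf_0$ is a bounded radial probability density. By Newton's theorem, $f_0=(4\pi)^{-1}\ln(|\cdot|/a)*\nu$. Set

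$$
A^{\sigma\tau}_x=\phi^<_{x\tau}\phi^<_{x\sigma},\qquad\mathcal A=\sum_{\sigma<\tau}\|A^{\sigma\tau}_x\psi\|_\Lambda^2\le C|\Lambda|.
$$

As a function of $x$, the operator $A_x^{\sigma\tau}$ contains only frequencies $|P|\le4$.

**Step 1: The potential energy.** Dropping the interaction between equal spins, we bound the potential energy from below by

$$
\frac12\sum_{\sigma\ne\tau}\iint V(z)\|a_{x\tau}a_{x+z,\sigma}\psi\|^2\,dx\,dz.
$$

We apply $\|\xi\|^2\ge2\operatorname{Re}\langle\zeta,\xi\rangle-\|\zeta\|^2$ with $\zeta=\lambda f_0(z)A^{\sigma\tau}_x\psi$. This gives

$$
\langle H_\Lambda\rangle_\psi\ge\sum_{\sigma,p}\Big(|p|^2\|a_{p\sigma}\psi\|^2+\lambda\hat\nu(p)\operatorname{Re}\langle D_{p\sigma}\psi,a_{p\sigma}\psi\rangle\Big)-\lambda^2\mathcal A\int\nu f_0,\tag{26}
$$

where

$$
D_{p\sigma}=|\Lambda|^{-1/2}\sum_{\tau\ne\sigma}\int_\Lambda e^{-ip\cdot x}a^*_{x\tau}A_x^{\sigma\tau}\,dx.
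$$

**Step 2: Momenta $|p|>K$.** Put

$$
u(p)=\frac{\hat\nu(p)^2\,\mathbb 1(|p|>K)}{4(|p|^2-K^{3/2})},\qquad\check u(x)=\frac1{|\Lambda|}\sum_pu(p)e^{ip\cdot x}.
$$

By completing the square, the terms with $|p|>K$ in (26) add up to at least

$$
K^{3/2}\langle\mathcal N_>\rangle_\psi-\lambda^2\sum_{\sigma,p}u(p)\|D_{p\sigma}\psi\|^2.\tag{27}
$$

For $|p|>K$, the creation operators in $D_{p\sigma}$ have momenta of length greater than $K-4>2$. We may thus replace $a_{x\tau}$ there by $\tilde a_{x\tau}=a_{x\tau}(\mathbb 1(|\cdot|>2))$, which commutes with all the operators $A$ and $A^*$. Consequently,

$$
\begin{aligned}
D^*_{p\sigma}D_{p\sigma}\le\{D^*_{p\sigma},D_{p\sigma}\}
&=\frac1{|\Lambda|}\sum_{\tau\ne\sigma}\int_\Lambda A_x^{\sigma\tau*}A_x^{\sigma\tau}\,dx\\
&\quad+\frac1{|\Lambda|}\sum_{\tau,\tau'\ne\sigma}\iint e^{ip\cdot(x-y)}\,\tilde a^*_{y\tau'}[A^{\sigma\tau'}_y,A_x^{\sigma\tau*}]\,\tilde a_{x\tau}\,dx\,dy.
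\end{aligned}
$$

Every term of the commutator contains a contraction. Its norm is therefore at most $C|\chi(x-y)|$, where $\chi(x)=|\Lambda|^{-1}\sum_{|p|\le2}e^{ip\cdot x}$.

By Parseval's identity, $\|\check u\chi\|_1\le\|\check u\|_2\|\chi\|_2\le C/K$. Also $\|\tilde a_{x\tau}\psi\|^2_\Lambda\le n_\tau\le C|\Lambda|$. Hence

$$
\sum_{\sigma,p}u(p)\|D_{p\sigma}\psi\|^2\le2\check u(0)\mathcal A+CK^{-1}|\Lambda|.\tag{28}
$$

As $\ell\to\infty$, the Riemann sum $\check u(0)$ converges to the corresponding integral. Its tails are uniformly small because $|\Lambda|^{-1}\sum_p\hat\nu(p)^2=\|\nu\|_2^2$. Dropping $K^{3/2}$ from the denominator changes the integral by $O(K^{-1/2})$. By (4),

$$
\int_{|p|>K}\frac{\hat\nu(p)^2}{2|p|^2}\frac{dp}{(2\pi)^2}=\frac1{4\pi}\iint\nu(x)\nu(y)\ln\frac{2e^{-\gamma_E}}{K|x-y|}\,dx\,dy+O(K^2R_0^2).
$$

On the other hand,

$$
\int\nu f_0=\frac1{4\pi}\iint\nu(x)\nu(y)\ln\frac{|x-y|}a\,dx\,dy.
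$$

The dependence on $\nu$ cancels in the sum of these two expressions. For large $\ell$ we obtain

$$
\int\nu f_0+2\check u(0)\le\frac1\lambda+CK^{-1/2}.\tag{29}
$$

**Step 3: Momenta $|p|\le K$.** The remaining interaction terms in (26) equal

$$
\lambda\operatorname{Re}\sum_{\sigma\ne\tau}\int_\Lambda\big\langle A_x^{\sigma\tau}\psi,\ a_{x\tau}\,a_{x\sigma}\big(\hat\nu\,\mathbb 1(|\cdot|\le K)\big)\psi\big\rangle\,dx.
$$

Since $|1-\hat\nu(p)|\le|p|^2R_0^2$, (11) shows that replacing $\hat\nu$ by $1$ costs at most $C\lambda K^3R_0^2|\Lambda|\le CL^{-4}|\Lambda|$.

Next we replace $a_{x\tau}$ by $\phi_{x\tau}$. In the difference, the particle of spin $\tau$ has momentum larger than $K$. By momentum conservation, the particle of spin $\sigma$ then lies in the shell $K-4\le|p|\le K$. The field restricted to this shell has norm at most $CK^{1/2}$. The replacement therefore costs at most

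$$
C\lambda\big(K|\Lambda|\langle\mathcal N_>\rangle_\psi\big)^{1/2}\le\tfrac12K^{3/2}\langle\mathcal N_>\rangle_\psi+C\lambda^2K^{-1/2}|\Lambda|.
$$

**Step 4: Collecting the terms.** Write $B_x^{\sigma\tau}=\phi_{x\tau}\phi_{x\sigma}$. By (26)–(29) and Step 3,

$$
\begin{aligned}
\langle H_\Lambda\rangle_\psi\ge{}&\sum_{\sigma,\,|p|\le K}|p|^2\|a_{p\sigma}\psi\|^2+\tfrac12K^{3/2}\langle\mathcal N_>\rangle_\psi-CL^{-5/2}|\Lambda|\\
&+\lambda\sum_{\sigma<\tau}\int_\Lambda\big(2\operatorname{Re}\langle A_x^{\sigma\tau}\psi,B_x^{\sigma\tau}\psi\rangle-\|A_x^{\sigma\tau}\psi\|^2\big)\,dx.
\end{aligned}
$$

The second line equals $\lambda\langle W\rangle_\psi-\lambda\sum_{\sigma<\tau}\|(B_x^{\sigma\tau}-A_x^{\sigma\tau})\psi\|_\Lambda^2$. The lemma now follows from (14). ∎

**Lemma 9 (Upper comparison).** *Let $V$ satisfy Assumption 1 with $R_0\le L^{-10}$. Take $\ell=L^7$ and $r_\sigma$ as in (10). Then*

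$$
\inf\operatorname{spec}H_\Lambda\le\big(e_*+CM^2L^{-5/2}\big)|\Lambda|.
$$

*Proof.* Put $b=L^{-9}$, $K=L^{19/2}$ and $\lambda=4\pi/\ln(b/a)$. Let $\omega$ be the uniform probability measure on the circle $|z|=b$. Then $\hat\omega(k)=J_0(b|k|)$. Since $Kb=L^{1/2}$, (4) gives

$$
X=\ln\frac{2e^{-\gamma_E}}b+O(L^{-1/2}).
$$

Thus (22) holds. Let $\Phi$ be the state from Lemma 7(ii). It is a trigonometric polynomial in the particle positions.

Let $f$ be the minimizer in (3), extended by $1$ to $\Lambda$. Our trial state is $F\Phi$, where $F=\prod_{i<j}f_{ij}$ and $f_{ij}=f(x_i-x_j)$.

**Step 1: The energy of the trial state.** For real $h\in H^1\cap L^\infty$,

$$
\int\Big(\nabla f\cdot\nabla(fh)+\tfrac12Vf^2h\Big)=\frac\lambda2\int h\,d\omega.\tag{30}
$$

For $h$ supported in $|x|<b$, this is the Euler–Lagrange equation of (3) tested with $fh$. For $h$ supported in $|x|>R_0$, it follows from the explicit form of $f$. A partition of unity gives the general case.

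Let $F_{ij}$ be the product $F$ with the factor $f_{ij}$ omitted. Then

$$
|\nabla_i(F\Phi)|^2=F^2|\nabla_i\Phi|^2+\sum_{j\ne i}\nabla_if_{ij}\cdot\Big(\nabla_i\big(f_{ij}F_{ij}^2|\Phi|^2\big)-F|\Phi|^2\nabla_iF_{ij}\Big).
$$

We apply (30) in the variable $x_i$ with $h=F_{ij}^2|\Phi|^2$, use $0\le f\le1$, and sum over $i$. This yields

$$
\langle F\Phi,H_\Lambda F\Phi\rangle\le\langle\mathbb H\rangle_\Phi+\mathcal E_2+\mathcal E_3,
$$

where

$$
\mathcal E_2=\frac\lambda2\sum_\sigma\int\|\phi_{x+z,\sigma}\phi_{x\sigma}\Phi\|_\Lambda^2\,\omega(dz),
$$

$$
\mathcal E_3=\sum_{\sigma,\tau,\tau'}\iint|\nabla f(z)||\nabla f(z')|\,\|\phi_{x+z',\tau'}\phi_{x+z,\tau}\phi_{x\sigma}\Phi\|^2_\Lambda\,dz\,dz'.
$$

**Step 2: The error terms.** For $\xi=\Phi$, the right side of (14) is at most $CM^2L^{-2}|\Lambda|$. For equal spins,

$$
\phi^<_{x+z,\sigma}\phi^<_{x\sigma}=(\phi^<_{x+z,\sigma}-\phi^<_{x\sigma})\phi^<_{x\sigma},
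$$

which has norm at most $C|z|$. Hence $\mathcal E_2\le CM^2L^{-3}|\Lambda|$.

In $\mathcal E_3$ we write $\phi\phi\phi=\phi(\phi\phi-\phi^<\phi^<)+\phi\phi^<\phi^<$. In the first term we use $\|\phi\|\le CK$ and (14). In the second we move $\phi$ to the right and use $\|\phi_{x\sigma}\Phi\|_\Lambda^2=n_\sigma$. The squared norm in $\mathcal E_3$ is thus at most $CK^2M^2L^{-2}|\Lambda|$.

Since $f$ is nondecreasing and explicit beyond $R_0$,

$$
\|\nabla f\|_1\le2\pi R_0+\frac{2\pi b}{\ln(b/a)}\le\frac{Cb}L.
$$

Therefore $\mathcal E_3\le C(Kb)^2M^2L^{-4}|\Lambda|=CM^2L^{-3}|\Lambda|$.

**Step 3: The norm.** We have $F^2\ge1-\sum_{i<j}\mathbb 1(|x_i-x_j|\le b)$. By (14), $\|\phi_{x+z,\sigma}\phi_{x\tau}\Phi\|^2_\Lambda\le C|\Lambda|$ for all $z$. Hence

$$
\|F\Phi\|^2\ge1-Cb^2|\Lambda|=1-CL^{-4}.
$$

Combining the three steps with Lemma 7(ii) proves the claim. ∎

## 7 Conclusion of the proof of the main results

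*Proof of Theorem 1.* **Lower bound.** Suppose first that $V$ is bounded and that $R_0\le L^{-3}$. With the parameters of Lemma 8 we have $X=\ln K$, so (22) holds. On states with $n_\sigma$ particles of each spin, $\sum_\sigma|\mathcal M_\sigma-n_\sigma|=\mathcal N_>$. Lemmas 8 and 7(i) give, for large $\ell$,

$$
H_\Lambda\ge\big(e_*-CM^2L^{-5/2}\big)|\Lambda|+\big(L^{-1/2}-CML^{-1}\big)\mathbb K+\big(\tfrac12K^{3/2}-C\big)\mathcal N_>.
$$

The last two terms are nonnegative for large $L$.

A Dirichlet state in $[0,\ell-1]^2$ is also a state on $\Lambda$, with the same energy. Since $n_\sigma/\ell^2\to\rho_\sigma$ as $\ell\to\infty$, we conclude that $e\ge e_*-CM^2L^{-5/2}$.

For general $V$, we apply this bound to $\min(V,n)\le V$ and let $n\to\infty$. The constant does not depend on $n$, and the scattering lengths converge to $a$.

**Upper bound.** Take $\ell=L^7$, $d=L^2$ and $r_\sigma=k_\sigma+C_0L^{-5}$. Let $\Psi$ be the normalized trial state from Lemma 9, extended periodically.

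We pass to Dirichlet conditions by a standard localization [Rob]. Choose a real smooth function $h$ supported in $(-d,\ell+d)^2$ with

$$
\sum_{m\in\ell\mathbb Z^2}h(x+m)^2=1,\qquad\sum_{m\in\ell\mathbb Z^2}|\nabla h(x+m)|^2\le Cd^{-2}.
$$

Then $\Psi\prod_jh(x_j)$ is a normalized state in the plane. Its kinetic energy exceeds that of $\Psi$ by at most $C|\Lambda|d^{-2}$. Its potential energy is at most that of $\Psi$, because $V$ is bounded by its periodization.

Place copies of this state on a square lattice of spacing $\ell'=\ell+2d+1$, and antisymmetrize. Different copies do not interact. If $C_0$ is large enough, then

$$
n_\sigma\ge\frac{\ell^2}{4\pi}\Big(r_\sigma-\frac C\ell\Big)^2\ge\rho_\sigma\ell'^2.
$$

Since $e$ is nondecreasing in the densities, we get

$$
e\le\frac{\langle H_\Lambda\rangle_\Psi+C|\Lambda|d^{-2}}{\ell'^2}\le e_*+CM^2L^{-5/2}.
$$

Undoing the scaling $k_F=1$ gives (8). ∎

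*Proof of Corollary 2.* **Step 1: The tail of the potential.** In this step constants may depend on $V$. For large $r$, the radial solution of the scattering equation satisfies $f(r)/(rf'(r))=\ln(r/a_r)$. Differentiating and using $2(rf')'=rVf$ gives

$$
\frac{d}{dr}\ln a_r=\frac12rV(r)\ln^2\frac r{a_r}.
$$

Since $a_r$ is nondecreasing and $a_r\le r$, the limit $a$ is finite, and $0\le\ln(a/a_R)\le CR^{-\delta}\ln^2R$.

Choose $R=k_F^{-1}L^{-11}$. As $k_F\le Ce^{-L}$, we have $\ln(a/a_R)\le Ce^{-\delta L/2}$. Theorem 1 applies to $V\mathbb 1(|x|\le R)\le V$ and gives the lower bound.

For the upper bound we use the trial state of the truncated potential. In units with $k_F=1$, the omitted tail is supported in $|x|>L^{-11}$ and is bounded by $Ce^{-\delta L}|x|^{-2-\delta}$. Each cell of the trial state contains at most $CL^{14}$ particles. The tail thus adds at most $Ce^{-\delta L/2}$ to the energy per particle, which is negligible for small $k_F$.

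**Step 2: Equal densities.** Let $k_\sigma=k_\tau=1$. For $\Delta,\Delta'>0$,

$$
\frac1{\Delta+\Delta'}=\frac1{4\pi}\int_{\mathbb R}\frac{2\Delta}{\Delta^2+y^2}\,\frac{2\Delta'}{\Delta'^2+y^2}\,dy.
$$

Hence $S_{\sigma\tau}(k)=(4\pi)^{-1}\int_{\mathbb R}\Pi(k,y)^2\,dy$, where $\Pi$ is the Lindhard function

$$
\Pi(k,y)=\frac1{(2\pi)^2}\int_{|p|\le1<|p+k|}\frac{2\Delta}{\Delta^2+y^2}\,dp,\qquad\Delta=|p+k|^2-|p|^2.
$$

The constraint $|p+k|>1$ may be dropped. Indeed, the map $p\mapsto-p-k$ preserves the set $\{|p|\le1,\ |p+k|\le1\}$ and reverses the sign of $\Delta$. Integrating over the unit disc gives

$$
\Pi=\frac{\operatorname{Re}\big(\zeta-\sqrt{\zeta^2-1}\big)}{2\pi|k|},\qquad\zeta=\frac{|k|^2+iy}{2|k|}.
$$

Write $\zeta=\cosh(u+iv)$ with $u>0$ and $|v|<\pi/2$. Then

$$
|k|=2\cosh u\cos v,\qquad\Pi=\frac{e^{-u}\cos v}{2\pi|k|},\qquad d|k|\,dy=4|k|(\sinh^2u+\sin^2v)\,du\,dv.
$$

As $R\to\infty$, the condition $|k|\le R$ becomes $u\le\ln(R/\cos v)+o(1)$. Using $\int_{-\pi/2}^{\pi/2}\cos^2v\,\ln\cos v\,dv=\frac\pi4(1-2\ln2)$, we find

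$$
\begin{aligned}
\int_{|k|\le R}S_{\sigma\tau}\,\frac{dk}{(2\pi)^2}
&=\frac1{8\pi^4}\iint_{|k|\le R}e^{-2u}\cos^2v\,(\sinh^2u+\sin^2v)\,du\,dv\\
&=\frac1{64\pi^3}\Big(\ln R-\frac34+\ln2\Big)+o(1).
\end{aligned}
$$

Since $\rho_\sigma\rho_\tau/(4\pi)=1/(64\pi^3)$, this shows that

$$
G_{\sigma\tau}=-\frac{\rho_\sigma\rho_\tau}{4\pi}\Big(\frac34-\ln2\Big).
$$

Inserting this value in (7) proves (9). ∎

### AI declaration

This paper was written by an AI system.
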